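\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\title[Weak weak approximation in degree eight]{Weak weak approximation for genus-one families and Ch\^atelet varieties of degree eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

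\begin{document}

\begin{abstract}
We prove Colliot-Th\'el\`ene's conjecture on weak weak approximation for the varieties $y^2-az^2=F(t)$, where $F$ is a nonsingular form of degree eight in any number of variables over a number field. Over $\Q$ we also prove the corrected form of Mazur's conjecture for them. In dimension two these varieties are conic bundles with eight singular fibers, in general not birational to del Pezzo surfaces. The results are unconditional and allow $F$ to be irreducible. They come from a criterion for varieties in which two general points are joined by a curve of genus one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the following conjecture on the distribution of rational points among local points \cite[Conj.~3.5.8]{Ser}.

\begin{conjecture}[Colliot-Th\'el\`ene]
Every smooth unirational variety over a number field satisfies weak weak approximation.
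\end{conjecture}

Weak weak approximation asks that rational points approximate arbitrary local points, once a fixed finite set of places has been discarded (Section~\ref{sec:WWA}). By a theorem of Colliot-Th\'el\`ene and Ekedahl it implies the Hilbert property, that is, that the rational points do not form a thin set \cite[Thm.~3.5.7]{Ser}. The full conjecture would therefore solve the inverse Galois problem.

One way to attack the conjecture is to start from a rational point and manufacture others along curves of small genus, until the resulting parametrization is surjective on local points at almost all places. Swinnerton-Dyer \cite{SD01} did this for cubic surfaces, and Demeio and Streeter \cite{DS} for general surfaces with two conic fibrations. Demeio, Streeter and Winter \cite{DSW1} treated del Pezzo surfaces of degree two with a general point, using the anticanonical curve through two points. Curves of genus one have also been used for the weaker Hilbert property, in pencils by Corvaja and Zannier \cite{CZ} and in non-linear families in \cite{DSW2}.

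Our first result is a criterion of this kind. It concerns a \emph{connecting family} on a variety $V$: roughly, for each general $p\in V$, a rational fibration of $V$ in genus-one curves which all pass through $p$ (Definition~\ref{def:family}). We write $C_{p,x}$ for the curve of this fibration through $x$. We say that the family \emph{varies at $x$} if, for general $p$, the curve $C_{p,x}$ is defined and its $j$-invariant is a non-constant function of $p$.

\begin{theorem}\label{thm:1}
Let $V$ be a smooth geometrically integral variety over a number field $k$, and let $\cV$ be a model of $V$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V$ has a connecting family which varies at every geometric point;
\item there is a dominant rational map $\Phi\colon\A^N\dashrightarrow V$ whose generic fiber is geometrically integral.
\end{enumerate}
Then there is a finite set of places $S$ such that the closure of $V(k)$ in $\prod_{v\notin S}V(k_v)$ contains $\prod_{v\notin S}\cV(\cO_v)$. In particular, if $V$ is projective, it satisfies weak weak approximation.
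\end{theorem}

We use Theorem~\ref{thm:1} to study the equation $y^2-az^2=F(t)$. When $F$ is a separable binary form of even degree $r$, it defines a \emph{generalized Ch\^atelet surface} $X$. This is a conic bundle with $r$ singular fibers and $K_X^2=8-r$.

For $r\le4$, the closure of $X(k)$ was determined by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS87}. For $r=6$, Swinnerton-Dyer \cite{SD99} treated products of a quadratic and a quartic. For larger $r$, the known results assume Schinzel's hypothesis \cite{CS}, or a splitting of $F$ into factors of very small degree, as in the theorem of Browning, Matthiesen and Skorobogatov \cite{BMS} for linear factors over $\Q$. Conic bundles with a rational point and at most seven singular fibers are unirational by Koll\'ar and Mella \cite{KM}, and the minimal surfaces covered by \cite{DS} lie in this range. Mestre \cite{Mes} obtained unirationality for Ch\^atelet surfaces with $r=8$; see \cite{CGM} for other conic bundles with eight singular fibers. A minimal conic bundle with $r=8$ is not birational to a del Pezzo surface and has no second conic fibration \cite{Isk}. As far as we know, the conjecture was open for all such Ch\^atelet surfaces with $F$ irreducible. For forms in more variables one can use the circle method \cite{DeS}, but in degree eight it needs several hundred variables.

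Our main theorem settles the conjecture in degree eight, in every dimension. Let $n\ge1$ and $a\in k^*$, and let $F\in k[t_0,\dots,t_n]$ be a form of degree eight whose zero scheme in $\P^n$ is smooth. For $n=1$ this means that $F$ is separable. Let
\[
\pi\colon X\to\P^n,\qquad X\colon\ y^2-az^2=F(t)\,q^2,
\]
be the associated smooth projective conic bundle, with fiber coordinates $(y:z:q)$. We call a point $s\in\P^n$ with $F(s)\ne0$ a \emph{center} of $F$ if $F$ is invariant under a linear reflection sending $s$ to $-s$. There are only finitely many centers, and a general $F$ has none.

\begin{theorem}\label{thm:2}
Let $k$ be a number field and let $X$ be as above. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ satisfies weak weak approximation.
\item $X$ has the Hilbert property.
\item $X$ is unirational over $k$.
\item $X(k)$ is Zariski-dense.
\item Some point of $X(k)$ lies on a smooth fiber $\pi^{-1}(s)$, where $s$ is not a center of $F$.
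\end{enumerate}
\end{theorem}

\begin{remark}
If $n=1$ and $F$ has a rational center, then $F$ is an even polynomial in a suitable coordinate over $k$. Hence, if the Galois group of $F$ is primitive on the eight roots, condition (e) just says that $X(k)\neq\emptyset$. Condition (e) also holds, at $T=\infty$, for every monic octic $P(T)$ with distinct roots and no even translate. An example is $y^2+z^2=T^8-T-1$.
\end{remark}

\begin{remark}
We prove nothing about the Hasse principle, and we do not show that the Brauer--Manin obstruction accounts for the discarded places.
\end{remark}

Here is an outline of the proof. Let $p$ be a point of $X$ above $s$, and let $L$ be a line through $s$. The square root of $F(s)F|_L$ can be approximated to order four at $s$ by a one-parameter family of quartic forms. Each of these cuts out a curve of genus one on $X$, and together these curves form a connecting family. Division by a large prime on the curves moves an arbitrary local point away from any prescribed divisor. The delicate local points are those reducing to the singular point of a degenerate conic, and to reach them we let $p$ vary. We verify hypothesis (i) by letting $s$ approach two different zeros of $F|_L$ (Proposition~\ref{prop:varies}), and hypothesis (ii) by a ramification count (Proposition~\ref{prop:GIGF}).

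The same curves control the real points. Mazur's conjecture \cite{Maz92}, as corrected in \cite{CSS97}, predicts that the rational points of a smooth variety over $\Q$ are dense in every real component in which they are Zariski-dense.

\begin{theorem}\label{thm:3}
Let $k=\Q$. Then the rational points are dense in every connected component of $X(\R)$ which contains a point as in Theorem~\ref{thm:2}\textup{(e)}. In particular, the corrected Mazur conjecture holds for $X$.
\end{theorem}

\section{Genus-one families and weak weak approximation}

This section contains the proof of Theorem~\ref{thm:1}. We first recall how split fibers lead to approximation.

\subsection{Weak weak approximation}\label{sec:WWA}

Let $k$ be a number field. For a finite place $v$, we write $\cO_v$ for the ring of integers of $k_v$ and $\F_v$ for its residue field. A \emph{model} of a $k$-variety $V$ is a separated scheme of finite type over a ring of $S$-integers of $k$ with generic fiber $V$.

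\begin{definition}
A smooth geometrically integral $k$-variety $V$ satisfies \emph{weak weak approximation} if $V(k)$ is dense in $\prod_{v\notin S}V(k_v)$ for some finite set of places $S$.
\end{definition}

By the implicit function theorem, this property can be checked on a dense open subset. Following Skorobogatov \cite{Sko}, we call a scheme of finite type over a field \emph{split} if it has a non-empty geometrically integral open subscheme. The next lemma is standard.

\begin{lemma}\label{lem:split}
Let $\Psi\colon W\to V$ be a smooth morphism of $k$-varieties whose fiber over every scheme point of $V$ is split, and let $\cV$ be a model of $V$. Then $\cV(\cO_v)\subset\Psi(W(k_v))$ for almost all $v$.
\end{lemma}

\begin{proof}
By Noetherian induction, $V$ is a finite union of locally closed subvarieties $V_i$ for which there are open subschemes $W_i\subset\Psi^{-1}(V_i)$ with geometrically integral fibers over $V_i$. After inverting finitely many places, all of this spreads out, with $\Psi$ still smooth. The Lang--Weil estimates are uniform in families. So for almost all $v$, every $\F_v$-point of $\cV$ lifts to the model of $W$. Hensel's lemma finishes the proof.
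\end{proof}

\subsection{Connecting families}

Let $V$ be a smooth geometrically integral variety over a field of characteristic zero.

\begin{definition}\label{def:family}
A \emph{connecting family} on $V$ consists of
\begin{itemize}
\item a dense open subset $V_0\subset V$ and a morphism of varieties $p\colon B\to V_0$,
\item a smooth projective family $\cC\to B$ of geometrically connected curves of genus one,
\item a morphism $e\colon\cC\to V$, and an open subset $U\subset\cC$ meeting every fiber $\cC_b$,
\end{itemize}
subject to two conditions:
\begin{enumerate}
\item for every geometric point $b$ of $B$, the image $e(\cC_b)$ contains $p(b)$;
\item the morphism $(p,e)\colon U\to V_0\times V$ is an open immersion.
\end{enumerate}
We identify $U$ with its image in $V_0\times V$. For $(p,x)\in U$, we write $C_{p,x}$ for the fiber of $\cC\to B$ through this point and $j(p,x)$ for its $j$-invariant. The family \emph{varies at} a geometric point $x$ of $V$ if $U_x=\{p:(p,x)\in U\}$ is non-empty and $j(\cdot,x)$ is not constant on it.
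\end{definition}

We use the usual multiplication maps on curves of genus one (see for instance \cite{BT}). Let $\cL$ be a line bundle on $\cC$ of degree $d>0$ on the fibers. For a positive integer $\ell\equiv1\pmod d$, define a $B$-morphism $[\ell]\colon\cC\to\cC$ by
\[
\cO([\ell]Q)\cong\cO(\ell Q)\otimes\cL^{(1-\ell)/d}
\]
on each fiber. It is finite \'etale of degree $\ell^2$, and it is a torsor under $J[\ell]$, where $J$ is the relative Jacobian.

\begin{lemma}\label{lem:monodromy}
Let $\Omega$ be an algebraically closed field of characteristic zero. Let $E$ be an elliptic curve over $\Omega(u)$ whose $j$-invariant is non-constant of degree at most $D$. For every prime $\ell>\max(D,3)$, the Galois group of $\Omega(u)$ acts on $E[\ell]$ with image $\SL_2(\F_\ell)$.
\end{lemma}

\begin{proof}
The image $\Gamma$ lies in $\SL_2(\F_\ell)$ by the Weil pairing. The curve $E$ is a quadratic twist of the base change of a curve over $\Omega(j)$ with invariant $j$. For the latter curve, the Galois group surjects onto $\PSL_2(\F_\ell)$ \cite{Igu}. So the image of $\Gamma$ in $\PSL_2(\F_\ell)$ has index at most $D<\ell$. An element of order $\ell$ acts trivially on the cosets of this image, and therefore lies in it. Thus for every unipotent $g$ one of $\pm g$ lies in $\Gamma$, and $g^2\in\Gamma$. These squares generate $\SL_2(\F_\ell)$.
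\end{proof}

\begin{lemma}\label{lem:orbits}
Let $\ell$ be an odd prime, and let $\Gamma$ be a group of affine transformations of $\F_\ell^2$ whose group of linear parts is $\SL_2(\F_\ell)$. Then $\Gamma$ has an orbit with at least $\ell^2-1$ elements.
\end{lemma}

\begin{proof}
The translations in $\Gamma$ form an $\SL_2(\F_\ell)$-stable subspace. If it is non-zero, then $\Gamma$ is transitive. Otherwise $\Gamma\cong\SL_2(\F_\ell)$. Its central involution has a unique fixed point, which is then fixed by $\Gamma$, and $\Gamma$ is transitive on the other points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
By (ii), there are dense open subsets $A\subset\A^N$ and $V_1\subset V_0$ such that $\Phi\colon A\to V_1$ is a smooth surjective morphism with geometrically integral fibers.

\smallskip\noindent\textbf{Choice of $\ell$.}
Consider the closed subset $Z=\cC\setminus(U\cap e^{-1}(V_1))$. If $p(b)\in V_1$, then both $U$ and $e^{-1}(V_1)$ meet the irreducible curve $\cC_b$, the latter by condition (1). So $Z$ is finite over $p^{-1}(V_1)\subset B$. Let $M$ bound the number of points in its geometric fibers there.

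Next, the function $j(\Phi(u),x)$ is regular on the preimage of $U$ in $A\times V$. This preimage has a finite open cover, on each piece of which the function is a quotient of two polynomials in $u$, with coefficients regular in $x$ and with non-vanishing denominator. Let $D$ bound the degrees of these polynomials.

Choose a relatively ample $\cL$, of degree $d$, and a prime $\ell\equiv1\pmod d$ with $\ell>\max(D,3)$ and $\ell^2-1>M$. Put
\[
W=U\cap[\ell]^{-1}(U)\cap(V_1\times V_1),\qquad \Psi=e\circ[\ell]\colon W\to V.
\]
The morphism $\Psi$ is smooth, as it is an \'etale morphism to $U$ followed by a projection.

\smallskip\noindent\textbf{The fibers of $\Psi$ are split.}
Let $x$ be a scheme point of $V$, with residue field $\kappa$. By (i), $U_x$ is a non-empty open subset of $(V_0)_\kappa$, hence is smooth and geometrically integral. The scheme $Y=[\ell]^{-1}(U_x)$ is a torsor over $U_x$ under $J[\ell]$, and $\Psi^{-1}(x)$ is open in $Y$.

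By (i) again, $j(\Phi(u),x)$ is a non-constant function of $u$. On a general line in $\A^N_{\bar\kappa}$ it is therefore non-constant of degree at most $D$. By Lemma~\ref{lem:monodromy} and the Weil pairing, the geometric monodromy group of $J[\ell]$ over $U_x$ is $\SL_2(\F_\ell)$. By Lemma~\ref{lem:orbits}, $Y_{\bar\kappa}$ has a connected component of degree at least $\ell^2-1$ over $(U_x)_{\bar\kappa}$. There is only one such component, so it descends to a geometrically integral open subscheme $Y'\subset Y$.

Take a geometric point $(p,x)$ of $U_x$ with $p\in V_1$. Its preimages in $Y'$ are at least $\ell^2-1>M$ distinct points of $C_{p,x}$. One of them lies outside $Z$, and hence in $W$. So $Y'\cap\Psi^{-1}(x)$ is non-empty, and $\Psi^{-1}(x)$ is split.

\smallskip\noindent\textbf{Approximation.}
Let $W'=(\Phi\times\Phi)^{-1}(W)$, an open subset of $\A^{2N}$. The morphism $W'\to W$ is smooth and surjective with geometrically integral fibers. Hence the composite $W'\to V$ is smooth with split fibers. By Lemma~\ref{lem:split}, for $v$ outside a finite set $S$, every point of $\cV(\cO_v)$ lifts to $W'(k_v)$. Since $W'$ satisfies weak approximation, the theorem follows.
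\end{proof}

\section{Genus-one families on Ch\^atelet varieties of degree eight}

We now turn to the varieties of Theorem~\ref{thm:2}. Until the proof of that theorem, $k$ is any field of characteristic zero, and $a$, $F$ and $X$ are as in the introduction.

\begin{definition}
Let $V\subset X$ be the open subset $q\ne0$. Thus $V$ is the quotient of
\[
\{(t,y,z):\ t\in\A^{n+1}\setminus\{0\},\ y^2-az^2=F(t)\}
\]
by $\mathbb{G}_m$, acting with weights $(1,4,4)$. It is smooth and geometrically integral. Let $V_0\subset V$ be the subset $t_0F(t)\ne0$. We write its points as $p=(s,y_0,z_0)$, with $s_0=1$.
\end{definition}

For $p\in V_0$, the functions
\[
\eta=y_0y-az_0z,\qquad \zeta=y_0z-z_0y
\]
are obtained from $y,z$ by a linear substitution of determinant $F(s)\neq0$. In these coordinates $V$ has the equation
\begin{equation}\label{eq:eta}
\eta^2-a\zeta^2=F(s)F(t),
\end{equation}
and $p$ is the point $(t,\eta,\zeta)=(s,F(s),0)$.

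Let $L\subset\P^n$ be a line through $s$, and let $m$ be a non-zero linear form on $L$ vanishing at $s$. Consider the quartic forms $G$ on $L$ such that
\begin{equation}\label{eq:G}
G(s)=F(s),\qquad G^2\equiv F(s)F|_L\pmod{m^4}.
\end{equation}
Taylor expansion of the square root at $s$ shows that these forms exist and make up an affine line $\{G_0+\lambda m^4\}$. For each of them,
\[
h=\frac{G^2-F(s)F|_L}{m^4}
\]
is a quartic form on $L$.

\begin{definition}
Let $B$ be the variety of triples $(p,L,G)$ as above for which $h$ has four distinct zeros. Let $\cC\to B$ be the family of the double covers $aw^2=h(t)$ of the lines $L$. Let $e\colon\cC\to V$ send $(t,w)$ to the point above $t$ with
\[
\eta=G(t),\qquad\zeta=m(t)^2w.
\]
Finally, let $U\subset\cC$ be the open subset $t\ne s$.
\end{definition}

A change of $m$ by a scalar is absorbed by $w$, so these objects are well defined. The image of $e$ satisfies \eqref{eq:eta}, and the points above $t=s$ map to $p$. A point $x\in V$ above $t\neq s$ determines the line $L$, then the form $G$ through $G(t)=\eta(x)$, and then $w=\zeta(x)/m(t)^2$. These formulas are regular, so $U\to V_0\times V$ is an open immersion. The next lemma shows in particular that $B\ne\emptyset$. We thus obtain a connecting family.

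\begin{lemma}\label{lem:j}
Let $\Omega$ be algebraically closed of characteristic zero, let $P\in\Omega[T]$ be separable of degree eight, and let $\theta$ be a root of $P$. For $s\in\Omega$ with $P(s)\ne0$, let $G_s$ be the unique polynomial of degree at most four with
\[
G_s(s)=1,\qquad G_s^2\equiv P/P(s)\pmod{(T-s)^4},\qquad G_s(\theta)=0.
\]
Regard $h_s=(G_s^2-P/P(s))/(T-s)^4$ as a binary quartic. Then $h_s$ has distinct zeros for general $s$, and the $j$-invariant of $w^2=h_s$ is a non-constant function of $s$.
\end{lemma}

\begin{proof}
Let $\omega$ be any root of $P$, and substitute $s=\omega+\epsilon$ and $T=s+4\epsilon Y$. Then $T-\omega=\epsilon(1+4Y)$. As $\omega$ is a simple root,
\[
P(T)/P(s)\equiv1+4Y\pmod\epsilon\qquad\text{in }\Omega[[\epsilon]][Y].
\]
So $G_s=g(Y)+cY^4$, where $g\in\Omega[[\epsilon]][Y]$ is a cubic congruent to $g_0=1+2Y-2Y^2+4Y^3$, and
\[
c=-g(Y_\theta)/Y_\theta^4,\qquad Y_\theta=(\theta-s)/4\epsilon.
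\]
In both cases below, $c$ lies in $\Omega[[\epsilon]]$; write $c_0$ for its constant term. Since $g_0^2=1+4Y+20Y^4-16Y^5+16Y^6$, the quartic $(4\epsilon)^4h_s$ reduces modulo $\epsilon$ to
\begin{equation}\label{eq:limit}
(2c_0+20)+(4c_0-16)Y+(16-4c_0)Y^2+8c_0Y^3+c_0^2Y^4.
\end{equation}

First take $\omega=\theta$. Then $Y_\theta=-1/4$ and $c_0=-256\,g_0(-1/4)=-80$, so \eqref{eq:limit} equals
\[
4(4Y+1)(400Y^3-140Y^2+56Y-35).
\]
The cubic factor is irreducible over $\Q$, by Eisenstein's criterion at $7$. So this quartic has four distinct zeros, and the discriminant of $h_s$ is not identically zero.

Now take $\omega\ne\theta$. Then $Y_\theta^{-1}\in\epsilon\,\Omega[[\epsilon]]$, so $c_0=0$ and \eqref{eq:limit} equals $20-16Y+16Y^2$. As a binary quartic this has a double zero at infinity, so its discriminant $\Delta$ vanishes. On the other hand, the invariant $I=12b_0b_4-3b_1b_3+b_2^2$ of a quartic $\sum b_iY^i$ takes the value $256$ on it. Since $j$ is a non-zero constant times $I^3/\Delta$, it has a pole at $s=\omega$.
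\end{proof}

\begin{proposition}\label{prop:varies}
The connecting family $\cC$ varies at every geometric point of $V$.
\end{proposition}

\begin{proof}
Let $x=(t,y,z)$ be a geometric point. Choose a line $L$ through $t$, not contained in $\{t_0=0\}$, on which $F$ has eight distinct zeros. For $n=1$ take $L=\P^1$. For $n\geq2$ a general line through $t$ will do. Indeed, it is transverse to $\{F=0\}$ away from $t$, by generic smoothness of the projection from $t$. If $F(t)=0$, it is also transverse at $t$, because $\{F=0\}$ is smooth. We let $p$ range over the points of $V_0$ above $L\setminus\{t\}$.

Suppose that $y=z=0$. Then $F(t)=0$, and $\eta(x)=0$ for every $p$. So the form $G$ attached to $(p,x)$ is the one with $G(t)=0$. Lemma~\ref{lem:j}, applied to $F|_L$ with $\theta=t$, gives the result.

Suppose that $(y,z)\ne(0,0)$. For fixed $s$, the function $\eta(x)=y_0y-az_0z$ is not constant on the smooth conic $y_0^2-az_0^2=F(s)$. So $p\mapsto(s,G)$ is a dominant map to the irreducible surface of pairs $(s,G)$ with $s\in L$ and $G$ as in \eqref{eq:G}. By Lemma~\ref{lem:j}, applied with any root $\theta$, this surface contains a curve along which $j$ is generically defined and non-constant. The same then holds on the surface itself.
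\end{proof}

We next construct the map $\Phi$. Let $p_*\in V(k)$ lie above a point $s_*$ with $F(s_*)\ne0$. After a linear change of coordinates over $k$, we have $s_*=(1:0:\dots:0)$ and
\[
F=F(s_*)\,(t_0^8+F_2t_0^6+F_3t_0^5+\dots+F_8),
\]
with $F_i$ a form of degree $i$ in $t_1,\dots,t_n$. We assume that $s_*$ is not a center. Then $F_3,F_5,F_7$ are not all zero.

Let $K=k(d_2,\dots,d_n)$ be the function field of the space of lines through $s_*$, and put
\[
P(T)=F(T,1,d_2,\dots,d_n)/F(s_*)\in K[T].
\]
This polynomial is monic, separable and not even, and it has no term in $T^7$. Write
\[
P=\sigma^2-R,\qquad\sigma=T^4+\sigma_2T^2+\sigma_1T+\sigma_0,\qquad R=R_3T^3+R_2T^2+R_1T+R_0.
\]
In \eqref{eq:eta}, put $\eta=F(s_*)(\sigma+\lambda)$ and $\zeta=F(s_*)w$. This identifies $k(V)$ with the function field of the $K$-surface
\[
X_0\colon\ aw^2=H(\lambda,T),\qquad H=(\sigma+\lambda)^2-P=\lambda^2+2\lambda\sigma+R.
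\]
The surface $X_0$ is fibered in conics by $T$ and in curves of genus one by $\lambda$.

The following lemma is the unirationality step. Unirationality in this setting is due to Mestre \cite{Mes}. We give a proof, by Fermat's method of completing the square, in order to have the exact hypothesis.

\begin{lemma}\label{lem:phi}
There is a function $\varphi\in K(u)$ with a pole at $u=0$ such that the conic $aw^2=H(\lambda,\varphi(u))$ has a point over $K(u)$.
\end{lemma}

\begin{proof}
Put $\mu=u^2/a$ and $\lambda=1/(2\mu)$. The equation of $X_0$ becomes
\[
(uw)^2=\sigma+\mu R+\frac1{4\mu}=(T^2+\beta T+\gamma)^2+\delta T+\varepsilon,
\]
where $\beta=\mu R_3/2$, $\gamma=(\sigma_2+\mu R_2-\beta^2)/2$ and
\[
\delta=\sigma_1+\mu R_1-\beta(\sigma_2+\mu R_2)+\beta^3,\qquad
\varepsilon=\sigma_0+\mu R_0+\frac1{4\mu}-\gamma^2.
\]
The coefficient of $\mu^3$ in $\delta$ is $R_3^3/8$. If $\delta$ were zero, we would get $R_3=0$ and then $\sigma_1=R_1=0$, so $P$ would be even. Thus $\delta$ is a non-zero polynomial in $\mu$, and $\varphi=-\varepsilon/\delta$ has a pole at $u=0$. For $T=\varphi$ we may take $w=(\varphi^2+\beta\varphi+\gamma)/u$.
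\end{proof}

\begin{proposition}\label{prop:GIGF}
If $V$ has a point $p_*$ as above, then there is a dominant rational map $\A^{n+2}\dashrightarrow V$ over $k$ whose generic fiber is geometrically integral.
\end{proposition}

\begin{proof}
Let $X_1$ be the base change of $X_0$ along $T=\varphi(u)$. By Lemma~\ref{lem:phi} it is a conic bundle with a section over the $u$-line, so it is $K$-rational. Let $\nu\ge1$ be the degree of $\varphi$.

\smallskip\noindent\textbf{A map to the $T$-line.}
The polynomial $H$ is monic of degree two in $\lambda$, and $P$ is not a square. So $H$ is irreducible in $\bar K[\lambda,T]$. As a quartic in $T$ over $\bar K(\lambda)$, it therefore has four distinct roots, none of which lies in $\bar K$.

Let $C$ and $C_1$ be the smooth projective models of the generic fibers of $X_0$ and $X_1$ over the $\lambda$-line. The double cover $T\colon C\to\P^1$ has genus one, and it is \'etale above every point of $\P^1(\bar K)$. The branch points of $\varphi$ all lie in $\P^1(\bar K)$. So $C_1$ is a double cover of the $u$-line with $4\nu$ branch points. It is geometrically integral of genus $2\nu-1$, and the ramification divisor of the projection $\rho\colon C_1\to C$ has degree $4\nu-4$.

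Define $[3]$ on $C$ using $\cL=T^*\cO(1)$, and put
\[
\psi=T\circ[3]\circ\rho\colon C_1\to\P^1.
\]
This map has degree $18\nu$. Since $[3]$ is \'etale, the part of the ramification divisor of $\psi$ lying above $\P^1(\bar K)$ has degree at most $4\nu-4$.

\smallskip\noindent\textbf{Its generic fiber.}
Regard $\psi$ as a rational function on $X_1$. We claim that $\bar K(\psi)$ is algebraically closed in $\bar K(X_1)$. Otherwise there is a cover $\xi\colon Z\to\P^1$ of smooth projective connected curves over $\bar K$, of degree $f\ge2$, such that $\psi=\xi\circ\psi'$ for a morphism $\psi'\colon C_1\to Z$ over $\bar K(\lambda)$. By the Riemann--Hurwitz formula, the ramification divisor of $\xi$ has degree at least $2f-2$. Its pullback by $\psi'$ lies above $\P^1(\bar K)$, is contained in the ramification divisor of $\psi$, and has degree at least
\[
(2f-2)\cdot\frac{18\nu}{f}\ \ge\ 18\nu\ >\ 4\nu-4.
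\]
This is a contradiction. As the characteristic is zero, $\psi\colon X_1\dashrightarrow\P^1$ has geometrically integral generic fiber.

\smallskip\noindent\textbf{The parametrization.}
Let $X_2$ be the pullback of the conic bundle $T\colon X_0\to\P^1$ along $\psi$, over a dense open subset of $X_1$. The map $[3]\circ\rho$ gives a rational section of $X_2\to X_1$. So $X_2$ is a $K$-rational threefold, and its function field is purely transcendental of degree $n+2$ over $k$. The other projection $X_2\to X_0$ is a base change of $\psi$, so its generic fiber is geometrically integral.
\end{proof}

\begin{remark}
A map with geometrically integral generic fiber sends non-thin sets to non-thin sets. Hence condition (e) of Theorem~\ref{thm:2} gives the Hilbert property over every Hilbertian field of characteristic zero.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
We have (a)$\Rightarrow$(b) by \cite[Thm.~3.5.7]{Ser}, and each of (b) and (c) implies (d). The group of linear automorphisms of a smooth form of degree eight is finite \cite{MM}. So $F$ has finitely many centers, and (d) implies (e).

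Assume (e). A smooth conic with a rational point has infinitely many, so we may take the given point in $V$. Proposition~\ref{prop:GIGF} gives (c), and it remains to prove (a).

\smallskip\noindent\textbf{Integral points.}
Let $\cV$ be the model given by the equation of $V$. By Propositions~\ref{prop:varies} and~\ref{prop:GIGF}, Theorem~\ref{thm:1} applies and provides a finite set $S$. We enlarge $S$ so that, for $v\notin S$, the place $v$ is finite, $2a$ is a unit at $v$, and $F$ has coefficients in $\cO_v$.

\smallskip\noindent\textbf{Approximation on the base.}
Let $S'$ be a non-empty finite set of places disjoint from $S$, and let $x_v\in X(k_v)$ for $v\in S'$. After moving these points slightly, we may write $x_v=(t_v,y_v,z_v)\in V(k_v)$, with $t_v$ a primitive vector over $\cO_v$ and $F(t_v)\neq0$.

The equation $y^2-az^2=F(t_v)$ has a solution in $\cO_v$. Indeed, if $a$ is not a square in $k_v$, the form $y^2-az^2$ is anisotropic over $\F_v$, so $y_v$ and $z_v$ are already integral. If $a=\alpha^2$ in $k_v$, we solve $y-\alpha z=1$ and $y+\alpha z=F(t_v)$. Thus $t_v$ lifts to $\cV(\cO_v)$. By Theorem~\ref{thm:1}, there is a point $x\in V(k)$ for which $t=\pi(x)$ is arbitrarily close to $t_v$ for all $v\in S'$.

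\smallskip\noindent\textbf{Approximation on the fiber.}
The morphism $\pi$ is smooth at each $x_v$. So if $t$ is close enough to the $t_v$, the conic $\pi^{-1}(t)$ is smooth and has $k_v$-points close to the $x_v$. It also has the rational point $x$, and so it satisfies weak approximation. This proves (a).
\end{proof}

We finish with the real points.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $s_*\in\P^n(\Q)$ be the image of the given point. Put
\[
\Sigma=\{t\in\pi(V(\Q)):F(t)\neq0\}.
\]
Let $\Sigma'\subset\P^n(\R)$ be the closed set of points all of whose neighborhoods meet $\Sigma$ in a Zariski-dense set. Let $\Theta$ be $\P^n(\R)$ if $a>0$, and $\{F>0\}$ if $a<0$.

The map $(d_2,\dots,d_n,u)\mapsto(\varphi:1:d_2:\dots:d_n)$ from Lemma~\ref{lem:phi} is dominant, and it sends the rational points of a dense open set into $\Sigma$. For general $d_i$, its value tends to $s_*$ as $u\to0$. Hence $s_*\in\Sigma'\cap\Theta$. We show that $\Sigma'\cap\Theta$ is open.

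Let $t^*\in\Sigma'\cap\Theta$. Choose $x^*\in V(\R)$ above it with $(y,z)\ne(0,0)$, so that $\pi$ is a submersion at $x^*$. The set $V(\Q)$ is Zariski-dense by Theorem~\ref{thm:2}. By Proposition~\ref{prop:varies}, we can therefore choose $p_1,\dots,p_n\in V_0(\Q)$, above points $s_1,\dots,s_n$, such that
\begin{itemize}
\item $(p_i,x^*)\in U$, and the coordinate $\zeta$ attached to $p_i$ does not vanish at $x^*$;
\item the lines joining $t^*$ to the $s_i$ have independent directions at $t^*$.
\end{itemize}
The first condition says that the double cover $C_{p_i,x^*}$ of the $i$-th line is \'etale at $x^*$.

Work in an affine chart around $t^*$. Let $I_i(t)$ be the open segment of a small fixed length centered at $t$ on the line through $t$ and $s_i$. By continuity, $x^*$ has an open neighborhood $\mathcal N\subset V(\R)$, on which $\pi$ is a submersion, with the following property. For $x\in\mathcal N$ and each $i$, we have $(p_i,x)\in U$, and the image of the component of $C_{p_i,x}(\R)$ through $x$ contains $I_i(\pi(x))$.

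Let $\cL$ be the pullback of $\cO(1)$ to $C_{p_i,x}$. By Mazur's torsion theorem \cite{Maz77}, for $x\in V(\Q)$ the class of $\cO(2x)\otimes\cL^{-1}$ has either infinite order or order at most $12$. Only finitely many points of each curve give a class of order at most $12$. So the order is infinite for all $i$ and all rational $x$ outside a proper Zariski-closed subset of $V$. For such an $x\in\mathcal N$, its translates by multiples of this class are dense in its component of $C_{p_i,x}(\R)$. Therefore $\Sigma\cap I_i(\pi(x))$ is dense in $I_i(\pi(x))$.

Rational points are dense in the real locus of each conic above $\Sigma$. So every $t'\in\Sigma\cap\pi(\mathcal N)$ outside a proper Zariski-closed subset is the image of such an $x$. Now let $t\in\Sigma'\cap\pi(\mathcal N)$. An open neighborhood of a point of $I_i(t)$ meets $I_i(t')$ for all $t'$ close to $t$. For a Zariski-dense set of such $t'$, it thus contains infinitely many points of $\Sigma$ on the line through $t'$ and $s_i$. It follows that $I_i(t)\subset\Sigma'$. Moving from $t^*$ along $I_1,\dots,I_n$ in turn, we cover a neighborhood of $t^*$, by the inverse function theorem.

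So $\Sigma'\cap\Theta$ is open and closed in $\Theta$, and it contains the component $\Theta^\circ$ of $s_*$. Since $\{F=0\}$ is smooth, the given component of $X(\R)$ lies above the closure of $\Theta^\circ$. Its points on smooth fibers are dense in it and lie above $\Theta^\circ$. Each of them is a limit of real points on conics above $\Sigma$, and hence a limit of rational points.
\end{proof}

\end{document}
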